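\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hW}{\widehat W}
\newcommand{\hl}{\widehat\lambda}
\newcommand{\hr}{\widehat\rho}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\N}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\bd}{\mathbf d}
\newcommand{\gw}{\mathsf g}
\DeclareMathOperator{\ch}{ch}
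\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Wak}{Wak}

\title[Cells and associated varieties]{Two-sided cells and associated varieties of irreducible modules over affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$, and let $k>-h^\vee$ be an integer. Kazhdan--Lusztig theory attaches a two-sided cell, and hence a nilpotent orbit, to every irreducible highest weight $\hg$-module of level $k$ on which $\g$ acts locally finitely. We compute the associated variety of each of these modules. It is the closure of the Jordan class obtained from the Bala--Carter datum of the orbit by Barbasch--Vogan duality.

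It follows that two modules have the same associated variety if and only if they belong to the same two-sided cell, and that the variety is nilpotent if and only if the cell is finite. This is an affine counterpart of the theorems of Borho--Brylinski, Joseph and Barbasch--Vogan on primitive ideals. For the vacuum module it gives the conjecture of Shan, Yan and Zhao at integer levels.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\g$ be a simple complex Lie algebra of type $A$, $D$ or $E$, and let $\hg$ be its affine Lie algebra. Fix an integer $k>-h^\vee$. An irreducible $\hg$-module $L$ with integral highest weight of level $k$ is labelled by an element $w$ of the affine Weyl group $\hW$. By Lusztig's theorem, the two-sided cell of $w$ determines a nilpotent orbit $\OO(L)$. Bezrukavnikov, Kac and Krylov \cite{BKK} showed that this orbit governs the character formula for $L$, and they made the formula explicit when $\OO(L)$ is subregular. It is natural to ask what $\OO(L)$ says about the module itself.

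For finite dimensional Lie algebras the answer is classical. The annihilator of an irreducible highest weight module has an irreducible associated variety \cite{BB,J}, and for integral weights this variety depends on the two-sided cell and determines it \cite{BV1}. The aim of this paper is to prove the affine version of this statement. In it \emph{all} nilpotent orbits occur, not only the special ones.

\subsection{Associated varieties of irreducible modules}
Assume that $\g$ acts on $L$ locally finitely, as in \cite{BKK}. The associated variety $X(L)\subset\g$ is the support of $L/(t^{-2}\g[t^{-1}])L$, see \cite{A}. Choose a Levi subalgebra $\fl$, with center $\fz$, which meets $\OO(L)$ in a distinguished orbit $\OO_\fl$. Our main result (Theorem~\ref{main}) is the equality
\[
X(L)=\overline{G\cdot(\fz+\bd(\OO_\fl))},
\]
where $\bd$ is the Barbasch--Vogan duality for $\fl$. The right hand side determines the pair $(\fl,\OO_\fl)$. Thus taking associated varieties realizes Lusztig's bijection between two-sided cells and nilpotent orbits, with the orbits listed as in the Bala--Carter classification.

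Previous work has concentrated on the vacuum module, that is, on the simple affine vertex algebra $L_k(\g)$. Arakawa \cite{A} treated admissible levels, and Arakawa and Moreau \cite{AM1,AM2} found the first non-admissible examples. Shan, Yan and Zhao \cite{SYZ1,SYZ2} conjectured the answer for $L_k(\g)$, and the form of our formula is taken from their conjecture. Adamovi\'c, Dai and Sun \cite{ADS} determined when $X(L_k(\g))$ is nilpotent, and $X(L_k(\mathfrak{sl}_n))$ is computed in \cite{TA}. For a fixed $\g$, vacuum modules of integer level realize only one chain of at most $h^\vee$ orbits. Moreover, the case of a general module cannot be read off from the vertex algebra that acts on it faithfully: the variety of this vertex algebra can be strictly larger than $X(L)$ (Example~\ref{ex}).

\subsection{Characters, Springer theory and Wakimoto modules}
As in \cite{BKK}, we view the coefficients of the character formula as a functional on the equivariant $K$-theory of an open part of the Springer resolution. We use this description to derive difference equations for the coefficients, and from them the exponential growth of $\ch L$. We then show that a non-nilpotent point of $X(L)$ forces the annihilator of $L$ to be induced from a Levi subalgebra. The growth identifies the orbit from which it is induced.

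Several ingredients have predecessors. Asymptotics of characters go back to \cite{KW}. Parabolic Wakimoto homomorphisms and growth estimates are applied to $L_k(\g)$ in \cite{ADS}, and irregular Wakimoto modules were introduced in \cite{Fe}. Annihilators in the universal vertex algebra were studied in \cite{FM}. The minimal ideal in Proposition~\ref{duflo} is an analogue of the socle of a primitive quotient, see \cite{CEO} for a monoidal version. Lemma~\ref{iota} is a variant of the usual finiteness argument for fusion products \cite{Mi}. The proof of Proposition~\ref{nilp}(a) is modelled on the test functions of \cite{BM}.

\subsection{Structure of the paper}
Section~\ref{s:prelim} collects the known results that we use and states the main theorem. In Section~\ref{s:ann} we prove that $X(L)$ depends only on the annihilator of $L$. Section~\ref{s:growth} estimates the growth of characters, and Section~\ref{s:nilp} treats nilpotent points of $X(L)$. Section~\ref{s:wak} is devoted to Wakimoto modules. The main theorem is proved in Section~\ref{s:proof}. In Section~\ref{s:gen} we comment on the cases that we do not cover.

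\section{Affine Lie algebras, cells and the main result}\label{s:prelim}

\subsection{Notation and known results}

\subsubsection{Modules}
We will argue by induction on the rank, so we allow $\g$ to be semisimple with simply laced factors. Fix $\kappa\in\Z_{>0}$ and give a simple factor $\g_i$ the level $\kappa-h_i^\vee$. For simple $\g$ this means $\kappa=k+h^\vee$. The results quoted below extend to products factor by factor.

Normalize the invariant form by $(\alpha,\alpha)=2$ for all roots $\alpha$. We use it to identify $\h$ with $\h^*$, and $\g$ with $\g^*$ and with its Langlands dual. Let $G\supset B$ be the adjoint group and its Borel subgroup, $\fn$ the nilradical of $\operatorname{Lie}B$, and $\N$ the nilpotent cone. Let $W$ be the Weyl group, $\varepsilon$ its sign character and $Q$ the root lattice. We have $\hW=Q\rtimes W$, and $t_\eta$ denotes the translation by $\eta\in Q$.

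Let $V=V(\g)$ be the universal affine vertex algebra of our level, with the Sugawara operators $L_n$. A \emph{module} is a smooth $\hg$-module of this level, or equivalently a $V$-module. We write $y_m=yt^m$ for $y\in\g$. Submodules of $V$ are the same as ideals, and
\[
\Ann M=\{a\in V\mid Y(a,z)M=0\}
\]
is an ideal. A module in category $\mathcal O$ is \emph{ordinary} if $\g$ acts on it locally finitely. Its irreducible subquotients are its \emph{constituents}, and $M^\vee$ is the contragredient module.

For a finitely generated ordinary $M$, the space $M/(t^{-2}\g[t^{-1}])M$ is a finitely generated graded module over $S(\g t^{-1})=\C[\g]$. Its support $X(M)$ is a closed $G$-stable cone. By Nakayama's lemma, $x\in X(M)$ if and only if there is $0\ne\psi\in M^*$ such that
\begin{equation}\label{psi}
\psi(y_{-m}u)=\delta_{m,1}(x,y)\psi(u)\qquad(y\in\g,\ m\geqslant1,\ u\in M).
\end{equation}
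The \emph{growth} of $M$ is
\[
\gw(M)=\limsup_{t\to0^+}\frac{12t}{\pi}\log\operatorname{tr}_Me^{-2\pi tL_0}.
\]
One free boson has growth $1$.

\subsubsection{Characters}
Put $C_w=\sum_vP_{v,w}(1)v\in\Z\hW$. The structure constants of this basis are nonnegative \cite{Lu1}. Let $c_w$ be the dual functionals. Up to sign, $c_w(v)$ is the value $Q_{w,v}(1)$ of an inverse Kazhdan--Lusztig polynomial.

Let $\Lambda$ be an integral weight of our level and $\hl$ the dominant element of $\hW(\Lambda+\hr)$. Let $w$ be the longest element with $w(\Lambda+\hr)=\hl$. We write $L(\Lambda)=L(w,\hl)$. If $\widehat R$ is the Weyl denominator, then by \cite[Theorem 1.1]{KT2}
\begin{equation}\label{char}
\widehat R\ch L(w,\hl)=\sum_{v\in\hW}c_w(v)e^{v^{-1}\hl}.
\end{equation}
If $w$ is not the longest element of $\operatorname{Stab}(\hl)w$, the right hand side vanishes. For nonintegral $\Lambda$ the same formula holds with the integral Weyl group in place of $\hW$.

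Let $\hW^f$ be the set of shortest elements of the cosets $vW$. The module $L(w,\hl)$ is ordinary if and only if $w\in\hW^f$ \cite[Section 3]{BKK}. In this case $c_w(vu)=\varepsilon(u)c_w(v)$ for $u\in W$.

\subsubsection{Cells}
Let $\OO(w)$ be the nilpotent orbit attached to the two-sided cell of $w$ in \cite{Lu4}, and put $\OO(L(w,\hl))=\OO(w)$. We write $\leqslant$ for the closure order on orbits. In the Springer correspondence the trivial representation corresponds to the regular orbit. We use the following facts.
\begin{enumerate}
\item[(C1)] $w\leqslant_{LR}w'$ if and only if $\OO(w)\leqslant\OO(w')$ \cite[Theorem 4(b)]{B1}.
\item[(C2)] Every two-sided cell meets $\hW^f$ in a single left cell \cite{LX}. A two-sided cell is finite if and only if its orbit is distinguished \cite{Lu4}. A left cell and a right cell of the same two-sided cell always meet, and their intersection is infinite if the orbit is not distinguished \cite{BO}.
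\item[(C3)] Let $\hW_J$ be a finite standard parabolic subgroup. Suppose that $w$ lies in a two-sided cell of $\hW_J$ with special representation $E$. Then the Springer representation of $\OO(w)$ is the truncated induction $j_{\hW_J}^WE$ \cite[\S6]{Lu4}. In particular, the cell of a special orbit meets $W$.
\end{enumerate}

\subsubsection{The Springer resolution}
We identify the anti-spherical module $\Z\hW\otimes_{\Z W}\Z_{\mathrm{sign}}$ with $K^G(T^*(G/B))=K^B(\fn)=\Z[Q]$ by $t_\eta\otimes1\mapsto e^\eta$. For an orbit $\OO$ let $U_\OO\subset\N$ be the union of all orbits $\geqslant\OO$. Put
\[
\mathcal I_\OO=\ker\big(K^B(\fn)\to K^B(\fn\cap U_\OO)\big).
\]
This ideal is spanned by the classes of equivariant complexes that are acyclic on $\fn\cap U_\OO$. It is stable under $W$ and under $e^\eta\mapsto e^{-\eta}$. We need one more fact \cite[\S11.3]{B2}, \cite[Section 4.2]{BKK}.
\begin{enumerate}
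\item[(C4)] The classes supported over $\overline\OO$ are spanned by the $C_w\otimes1$ with $\OO(w)\leqslant\OO$. The ideal $\mathcal I_\OO$ is spanned by the $C_w\otimes 1$ with $\OO(w)\not\geqslant\OO$.
\end{enumerate}
In particular, for $w\in\hW^f$ the functional $e^\eta\mapsto c_w(t_\eta)$ vanishes on $\mathcal I_{\OO(w)}$.

\subsubsection{Duality and Jordan classes}
The Barbasch--Vogan duality $\bd$ reverses the closure order. One has $\bd^2(\OO)\geqslant\OO$, with equality for special orbits, and distinguished orbits are even, hence special. For an orbit $\OO'$ of a Levi subalgebra put $\Sat\OO'=G\cdot\OO'$. The orbit $\bd(\Sat\OO')$ is induced from $\bd(\OO')$ \cite[Appendix]{BV2}.

Write $\OO=\Sat\OO_\fl$ with $\OO_\fl$ distinguished in a Levi subalgebra $\fl$, and let $\fz(\fl)$ be the center of $\fl$. Define
\[
\cS(\OO)=\overline{G\cdot(\fz(\fl)+\bd(\OO_\fl))}.
\]
This is the closure of a Jordan class. It contains the induced orbit $\bd(\OO)$, see \cite{BK}. If $\mathfrak m$ is any Levi subalgebra and $\OO'$ is an orbit of $[\mathfrak m,\mathfrak m]$, then the definition gives
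\begin{equation}\label{trans}
\cS(\Sat\OO')=\overline{G\cdot(\fz(\mathfrak m)+\cS(\OO'))}.
\end{equation}

\subsection{Main result}

\begin{Thm}\label{main}
For every irreducible ordinary module $L$ we have $X(L)=\cS(\OO(L))$.
\end{Thm}

Let $H_f$ be the Drinfeld--Sokolov reduction for a nilpotent element $f$, and let $S_f$ be the Slodowy slice.

\begin{Cor}\label{cor1}
Let $L$ and $L'$ be irreducible ordinary modules, possibly for different values of $\kappa$.
\begin{enumerate}
\item[(a)] $X(L)$ is irreducible, and $X(L)=X(L')$ if and only if $L$ and $L'$ belong to the same two-sided cell.
\item[(b)] $X(L)\subset\N$ if and only if the cell of $L$ is finite.
\item[(c)] $H_f(L)\ne0$ if and only if $f\in\overline{\bd(\OO(L))}$. The associated variety of $H_f(L)$ is $\cS(\OO(L))\cap S_f$. If the cell is finite and $f\in\bd(\OO(L))$, then $H_f(L)$ is nonzero and $C_2$-cofinite.
\end{enumerate}
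\end{Cor}

By (C2), every nilpotent orbit occurs in every regular block.

\begin{Cor}[Conjectured in \cite{SYZ1}]\label{cor2}
Let $\g$ be simple and let $\OO_\kappa$ be the dense orbit in $\{e\in\N\mid(\ad e)^{2\kappa}=0\}$. Then $X(L_k(\g))=\cS(\OO_\kappa)$.
\end{Cor}

\begin{Example}\label{ex}
The modules whose characters are computed in \cite{BKK} have subregular orbit. Their associated variety is therefore the closure of the minimal nilpotent orbit in types $D$ and $E$. In type $A$ it is the closure of $G\cdot\C\varpi_1$, where $\varpi_1$ is the first fundamental weight.

Now take $\g$ of type $D_4$, with branching node $2$, and $\kappa=3$. Let $\hl=\Lambda_0+\Lambda_2$, and choose $w\in\hW^f$ in the right cell of $s_0s_1s_3s_4$. The module $L=L(w,\hl)$ has orbit $(3,2,2,1)$, so $\dim\fz(\fl)=1$. On the other hand, $V/\Ann L$ maps onto $L_{-3}(\g)$, whose orbit $(3,3,1,1)$ has $\dim\fz(\fl)=2$. Hence $X(V/\Ann L)\ne X(L)$.
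\end{Example}

\section{Annihilators}\label{s:ann}

\subsection{Whittaker vectors}
Let $x\in\g$. A nonzero vector $v$ is an \emph{$x$-Whittaker vector} if $y_mv=\delta_{m,1}(x,y)v$ for all $y\in\g$ and $m\geqslant1$.

\begin{Lem}\label{dual}
Let $L$ be irreducible and ordinary. Then $\Ann L^\vee=\Ann L$. If $x\in X(L)$, there is a module $M$ generated by an $x$-Whittaker vector with $\Ann M=\Ann L$.
\end{Lem}
\begin{proof}
Let $y_m$ act on $L^*$ as the transpose of $-y_{-m}$. A functional satisfying \eqref{psi} for $-x$ is an $x$-Whittaker vector, and it generates a smooth submodule $M\subset L^*$. On $M$ and on $L^\vee$ the field of $a\in V$ is the transpose of $Y(e^{zL_1}(-z^{-2})^{L_0}a,z^{-1})$, see \cite{Li}. Ideals are stable under $L_0$ and $L_1$. Since $L$ is irreducible, both $M$ and $L^\vee$ separate the vectors of $L$. The claims follow.
\end{proof}

\begin{Lem}\label{lead}
Let $M$ be generated by an $x$-Whittaker vector $v$, and let $J\subset\Ann M$ be an ideal. If a finitely generated submodule $K\subset V/J$ acts nontrivially on $M$, then $x\in X(K)$.
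\end{Lem}
\begin{proof}
For $a\in K$ of conformal weight $\Delta$ put $F(a)=z^{2\Delta}Y(a,z)v\in M((z))$. The vectors killed by all fields of $K$ form a submodule, so $F\ne0$. The formula for normally ordered products gives, for $m\geqslant1$,
\begin{align*}
F(y_{-m}a)={}&z^{2m}\big(\partial^{(m-1)}y(z)\big)_+F(a)\\
&+(-1)^{m-1}\Big(z^m\big(y_0F(a)-F(y_0a)\big)+mz^{m-1}(x,y)F(a)\Big).
\end{align*}
The module $K$ is generated over $t^{-1}\g[t^{-1}]$ by a finite dimensional subspace. Induction on $\Delta$ shows that there is a largest $j$ with $F(K)\subset z^jM[[z]]$. By the displayed formula, the coefficient of $z^j$ in $F$ is a nonzero map $K\to M$ which satisfies \eqref{psi}.
\end{proof}

\subsection{The minimal ideal}

\begin{Lem}\label{pbw}
Let $M$ be a highest weight module, and let $M_0$ be its component of lowest energy. If an ideal $I$ annihilates $M$, then $\ch M\leqslant\ch M_0\cdot\ch(V/I)$ coefficientwise. In particular, $\gw(M)\leqslant\gw(V/I)$ if $M$ is ordinary.
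\end{Lem}
\begin{proof}
Filter $M=U(t^{-1}\g[t^{-1}])M_0$ and $V$ by the PBW degree. The modes $y_m$ with $m\geqslant0$ preserve the filtration of $M$. Hence for $a\in V$ the mode $a_{(-1)}$ acts on $\gr M$ as multiplication by the symbol of $a$. So $\gr M$ is a quotient of $M_0\otimes(\gr V/\gr I)$.
\end{proof}

\begin{Lem}\label{iota}
Let $L$ be irreducible and ordinary, and let $I=\Ann L$.
\begin{enumerate}
\item[(a)] $\gw(V/I)=\gw(L)$.
\item[(b)] $(V/I)^\vee$ is finitely generated, and $X((V/I)^\vee)\subset X(L)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Write $L=\bigoplus_{n\geqslant0}L[n]$ for the energy grading, and put $E=L[0]^*$. Let $\g[t^{-1}]$ act on $L\otimes E$, where it acts on $E$ by evaluation at $t=\infty$. Put $\sigma=1-t^{-1}$. Define
\[
\iota\colon V/I\to(L\otimes E)^*,\qquad \iota(a)(u\otimes b)=\langle b,Y(e^{L_1}a,1)u\rangle .
\]
In the coordinate $\epsilon=t-1$ we have $\sigma=\epsilon/(1+\epsilon)$, and $e^{L_1}$ conjugates $y\epsilon^m$ to $y\sigma^m$. So the commutator formula gives
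\begin{equation}\label{ward}
\iota(y_ma)=-\iota(a)\circ(y\sigma^m)\qquad(m\geqslant0).
\end{equation}

We claim that $\iota$ is injective. Otherwise its kernel, being $\g[t]$-stable, contains an irreducible $\g$-submodule $A$ killed by $t\g[t]$. By the Sugawara formula $A$ is homogeneous and $L_1A=0$. Hence $\langle b,Y(a,z)u\rangle=0$ for $a\in A$, $b\in E$ and $u\in L$. We have $[y_m,Y(a,z)]=z^mY(y_0a,z)$, and $E$ generates $L^\vee$. So $Y(a,z)=0$ on $L$, a contradiction.

Filter $L\otimes E$ by the energy in $L$. The leading term of the operator $y\sigma^m$ is $(-1)^my_{-m}\otimes1$.

(a) Let $A_n\subset L\otimes E$ be the sum of the images of all products $(y^1\sigma^{m_1})\cdots(y^j\sigma^{m_j})$ with $m_i\geqslant1$ and $\sum m_i>n$. By \eqref{ward}, $\iota(a)$ vanishes on $A_n$ if $a$ has weight $\leqslant n$. Since $L[0]$ generates $L$, a comparison of leading terms shows that $L[{\leqslant}n]\otimes E$ maps onto $(L\otimes E)/A_n$. Thus
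\[
\dim(V/I)[{\leqslant}n]\leqslant\dim E\cdot\dim L[{\leqslant}n],
\]
and $\gw(V/I)\leqslant\gw(L)$. The opposite inequality is Lemma~\ref{pbw}.

(b) Consider the coinvariants $F$ of $\g\otimes\sigma^2\C[\sigma]$ in $L\otimes E$. This is a filtered module over $S(\g\sigma)=\C[\g]$, and $\gr F$ is a quotient of $(L/t^{-2}\g[t^{-1}]L)\otimes E$. Hence $F$ is finitely generated, and the asymptotic cone of its support lies in $X(L)$.

Let $F'\subset V/I$ be the subspace killed by $t^2\g[t]$. It is the graded dual of the space of $t^{-2}\g[t^{-1}]$-coinvariants of $(V/I)^\vee$. By \eqref{ward}, $\iota$ embeds $F'$ in $F^*$. It also embeds the $t\g[t]$-invariants of $V/I$ in the finite dimensional space $(F/(\g\sigma)F)^*$. The latter fact means that $(V/I)^\vee$ is finitely generated. If a polynomial kills $F$, then it kills $F'$. Its top homogeneous component kills $F'$ too, because $F'$ is graded. Therefore $X((V/I)^\vee)$ lies in the asymptotic cone of the support of $F$.
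\end{proof}

\begin{Prop}\label{duflo}
Let $L$ be irreducible and ordinary, and let $I=\Ann L$. Then $V/I$ has an irreducible submodule $D$ which is contained in every nonzero submodule. We have
\[
\Ann D=I,\qquad\gw(D)=\gw(L),\qquad X(D)=X(L).
\]
\end{Prop}
\begin{proof}
By Lemma~\ref{iota}(b), $(V/I)^\vee$ has an irreducible quotient $D^\vee$, and $X(D^\vee)\subset X(L)$. Then $D\subset V/I$ is an irreducible submodule. It acts nontrivially on $L$, so $L$ is spanned by the vectors $a_{(n)}u$ with $a\in D$ and $u\in L$. By associativity, an ideal which kills $D$ also kills $L$. Thus $\Ann D=I$, and $\gw(D)=\gw(L)$ by Lemma~\ref{iota}(a). A nonzero ideal $K\subset V/I$ acts nontrivially on $D$, so $K\cap D\ne0$ and $D\subset K$.

By Lemmas~\ref{dual} and~\ref{lead}, $X(L')\subset X(D)$ for every irreducible ordinary $L'$ with annihilator $I$. In particular, $X(D^\vee)\subset X(L)\subset X(D)$. The Chevalley involution interchanges $X(D)$ and $X(D^\vee)$, so both inclusions are equalities.
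\end{proof}

\subsection{Annihilators and cells}

\begin{Lem}\label{right}
If $w\sim_Rw'$ and $L(w,\hl)$ is defined, then $L(w',\hl)$ is defined and has the same annihilator.
\end{Lem}
\begin{proof}
The first claim holds because left descent sets are constant on right cells. For the second one, suppose that $C_w$ occurs in $C_{w'}C_s$ for a simple reflection $s=s_\alpha$ and some $w'\ne w$ in the right cell of $w$. It suffices to show that $I=\Ann L(w,\hl)$ kills $L(w',\hl)$.

We have $ws<w$, so the root vector $f_\alpha$ acts injectively on $L=L(w,\hl)$. The operators $\ad e_\alpha$ and $\ad f_\alpha$ act locally nilpotently on the span of the modes of $I$. Hence $I$ kills the localization $L[f_\alpha^{-1}]$. It also kills the module $M$ obtained from $L[f_\alpha^{-1}]/L$ by twisting with $\exp(\ad e_\alpha)\exp(-\ad f_\alpha)\exp(\ad e_\alpha)$. Restricting to the $\mathfrak{sl}_2$ of $\alpha$, one sees that $M\in\mathcal O$ and
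\[
\widehat R\ch M=s(\widehat R\ch L)=\sum_vc_w(vs)e^{v^{-1}\hl}.
\]
The coefficient of $c_{w'}$ in the functional $v\mapsto c_w(vs)$ is $c_w(C_{w'}C_s)>0$. So $L(w',\hl)$ is a constituent of $M$.
\end{proof}

\begin{Lem}\label{sub}
Let $M$ be a quotient of $V$, and let $\OO$ be minimal among the orbits of its constituents. Then $M$ has a nonzero finitely generated submodule all of whose constituents have orbits $\geqslant\OO$.
\end{Lem}
\begin{proof}
Let $P_w$ be the projective cover of $L(w,\hl)$ in the block of $V$. We use Fiebig's description of these projectives \cite{Fi1,Fi2}, see also \cite[\S4]{SVV}. Let $R$ be the ring of polynomials on the affine Cartan subalgebra, and let $R'\subset R$ be the invariants of the stabilizer of $\hl$. Then, compatibly with composition,
\[
\Hom(P_{w'},P_w)\simeq\C\otimes_R\Hom^\bullet(B_{w'},B_w),
\]
where the $B_w$ are the indecomposable singular Soergel $(R,R')$-bimodules \cite{Wi}.

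Let $B_w^\vee$ be the dual bimodule. By the triangle identity, every morphism $B_{w'}\to B_w$ factors as
\[
B_{w'}\to B_{w'}\otimes_{R'}B_w^\vee\otimes_RB_w\to B_w\otimes_{R'}B_w^\vee\otimes_RB_w\to B_w .
\]
The second term is a sum of shifts of bimodules $B_v$ with $v\leqslant_{LR}w$ and $v\leqslant_{LR}w'$. By (C1), every morphism $P_{w'}\to P_w$ factors through a sum of modules $P_v$ with $\OO(v)\leqslant\OO(w)$ and $\OO(v)\leqslant\OO(w')$.

Now take a nonzero map $P_w\to M$ with $\OO(w)=\OO$, and let $K$ be its image. If $L(w',\hl)$ is a constituent of $K$, then some composition $P_{w'}\to P_w\to M$ is nonzero. Hence $\Hom(P_v,M)\ne0$ for some $v$ as above. By minimality, $\OO=\OO(v)\leqslant\OO(w')$.
\end{proof}

\section{Growth of characters via the Springer resolution}\label{s:growth}

\subsection{Two lemmas}
For a nilpotent orbit $\OO$ put $|\OO|^2=(h,h)$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple with $e\in\OO$. This number does not change under $\Sat$. For $\theta\in\h_{\mathbb R}$ put $\g_\theta=\bigoplus_{\alpha(\theta)\geqslant1}\g_\alpha$. The next lemma is the optimality of $h$ in the sense of Kempf \cite{Ke}.

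\begin{Lem}\label{kempf}
If $\OO$ meets $\g_\theta$, then $|\OO|\leqslant2|\theta|$, with equality only if $2\theta$ is conjugate to $h$. If $\OO'<\OO$, then $|\OO'|<|\OO|$.
\end{Lem}
\begin{proof}
Let $e\in\OO\cap\g_\theta$, and choose a compact form for which $e^*=f$. The parabolic subgroup of $\theta$ preserves $\g_\theta$. After conjugating $\theta$ by an element of this subgroup, we may assume that $\theta$ is Hermitian. Then
\[
(\theta,h)=([\theta,e],e^*)\geqslant(e,e^*)=(h,h)/2,
\]
and the first claim follows from the Cauchy--Schwarz inequality. The second claim follows from the first, because $\overline\OO=G\cdot\g_{h/2}$ and $h$ determines $\OO$.
\end{proof}

\begin{Lem}\label{poly}
For fixed $w$, the function $v\mapsto c_w(v)$ has polynomial growth in $\ell(v)$.
\end{Lem}
\begin{proof}
At negative level, $Q_{w,v}(1)$ is the multiplicity of $L(-w\hr-\hr)$ in the Verma module with highest weight $-v\hr-\hr$ \cite{KT1}. Let $p(v)=O(\ell(v)^2)$ be the height of $\hr-v\hr$. Comparing the principal specializations of the two characters, we get for $t>0$
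\[
Q_{w,v}(1)\,\chi(t)\leqslant e^{tp(v)},\qquad\chi(t)=\sum_{u\leqslant w}\varepsilon(uw)P_{u,w}(1)e^{tp(u)}>0 .
\]
The function $\chi$ is entire, so $\chi(t)\geqslant Ct^m$ for small $t$. Take $t=1/p(v)$.
\end{proof}

\subsection{The upper bound}
Let $\Pi$ be the product of the positive roots, $n$ its degree, and $r=\dim\h$. For $w\in\hW^f$, $\tau>0$ and $\xi\in\h_{\mathbb R}$ put
\[
\Sigma_w(\tau,\xi)=\sum_{\eta\in Q}c_w(t_\eta)\,\Pi(\xi-\eta)\,e^{-\pi\tau|\xi-\eta|^2}.
\]
Let $\kappa\xi$ be the finite part of $\hl$ and $q=e^{-2\pi t}$. Formula \eqref{char} and the Weyl dimension formula give
\begin{equation}\label{qchar}
\operatorname{tr}_{L(w,\hl)}q^{L_0}=\frac{\kappa^n\,q^{-|\rho|^2/2\kappa}}{\Pi(\rho)\prod_{m\geqslant1}(1-q^m)^{\dim\g}}\ \Sigma_w(\kappa t,\xi).
\end{equation}
By Lemma~\ref{poly}, $\widehat c_w(\theta)=\sum_\eta c_w(t_\eta)e^{2\pi i(\eta,\theta)}$ is a periodic distribution on $\h_{\mathbb R}$. Since $\Pi$ is harmonic, Hecke's identity for the Fourier transform gives
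\begin{equation}\label{fourier}
\Sigma_w(\tau,\xi)=i^n\tau^{-r/2-n}\big\langle\Pi\,\widehat c_w,\ e^{-2\pi i(\xi,\theta)-\pi|\theta|^2/\tau}\big\rangle .
\end{equation}
We regard $e^\eta$ as the function $e^{2\pi i(\eta,\theta)}$. By (C4),
\begin{equation}\label{kill}
\mathcal I_{\OO(w)}\cdot\widehat c_w=0 .
\end{equation}

\begin{Prop}\label{upper}
Let $w\in\hW^f$ and $\OO=\OO(w)$. The support of $\Pi\,\widehat c_w$ meets the ball $|\theta|\leqslant|\OO|/2$ only in the $W$-orbit of $h/2$. Consequently
\[
\gw(L)\leqslant\dim\g-3|\OO(L)|^2/\kappa
\]
for every irreducible ordinary $L$.
\end{Prop}
\begin{proof}
Let $\theta$ lie in the ball but not in $Wh/2$. Since $\mathcal I_\OO$ is $W$-stable, we may assume that $\theta$ is dominant. Then $\g_\theta\subset\fn$ is a $B$-stable subspace. Up to a monomial and a sign, the class of its structure sheaf is
\[
b_\theta=\prod_{\alpha>0,\ \alpha(\theta)<1}(1-e^{\alpha}).
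\]
By Lemma~\ref{kempf}, $\g_\theta$ does not meet $U_\OO$. Hence $b_\theta\in\mathcal I_\OO$. Near $\theta$, the function $b_\theta$ is a unit times the product of the positive roots vanishing at $\theta$, so it divides $\Pi$. By \eqref{kill}, $\Pi\,\widehat c_w$ vanishes near $\theta$.

Now \eqref{fourier} gives $\Sigma_w=O(e^{-\pi R^2/\tau})$ for every $R<|\OO|/2$, and the bound follows from \eqref{qchar}.
\end{proof}

\subsection{The lower bound for finite cells}

\begin{Prop}\label{lower}
If $L$ is irreducible and ordinary and $\OO(L)$ is distinguished, then $\gw(L)=\dim\g-3|\OO(L)|^2/\kappa$.
\end{Prop}
\begin{proof}
Put $\OO=\OO(L)$, and let $\Gamma$ be the left cell $\{w\in\hW^f\mid\OO(w)=\OO\}$. Let $\theta_0=h/2$ be dominant. It is integral, since $\OO$ is even, so its image in the maximal torus is $1$. Let $W_0$ be the stabilizer of $\theta_0$, let $P\supset B$ be its parabolic subgroup, and put $b=b_{\theta_0}$.

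\emph{Step 1: the leading term.} The intersection $\g_{\theta_0}\cap U_\OO$ is the single orbit $P\cdot e$. The centralizer of $e$ lies in $P$, and its reductive part $Z_e$ is finite. Suppose that $\phi\in\C[Q]^{W_0}$, regarded as a virtual character of $P$, vanishes on $Z_e$. Then $\phi$ defines the zero class on $P\cdot e$, so $\phi b\in\mathcal I_\OO\otimes\C$ and
\begin{equation}\label{phib}
\phi\, b\,\widehat c_w=0\qquad(w\in\Gamma).
\end{equation}
Near $\theta_0$ these functions $\phi$ generate the same ideal as the $W_0$-invariant polynomials vanishing at $\theta_0$. So near $\theta_0$ the distribution $\Pi\,\widehat c_w$ is killed by this ideal, and in particular it is supported at $\theta_0$. The same holds at the other points of $W\theta_0$. The Gaussian in \eqref{fourier} is $W$-invariant, so only its values at these points contribute. Together with Proposition~\ref{upper} this gives, as $\tau\to0$,
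\begin{gather*}
\Sigma_w(\tau,\xi)=\tau^{-r/2-n}e^{-\pi|\theta_0|^2/\tau}\big(A_w(\xi)+o(1)\big),\\
A_w(\xi)=\sum_{\theta\in W\theta_0}e^{-2\pi i(\xi,\theta)}H_{w,\theta}(\xi).
\end{gather*}
Here $H_{w,\theta}$ is a polynomial, which is zero only if $\Pi\,\widehat c_w$ vanishes near $\theta$. It is killed by every constant coefficient operator that has no constant term and is invariant under the stabilizer of $\theta$. The Laplacian $\nabla^2$ and the derivative along $\theta$ are such operators. Therefore
\begin{equation}\label{lap}
\nabla^2A_w=-4\pi^2|\theta_0|^2A_w .
\end{equation}
The function $A_w$ does not depend on the level. By \eqref{qchar}, we have to show that $A_w(\xi_0)\ne0$ if $L=L(w,\hl)$ and $\kappa\xi_0$ is the finite part of $\hl$.

\emph{Step 2: positivity.} Let $\hW_J$ be a finite standard parabolic subgroup with longest element $w_J$, so that $C_{w_J}=\sum_{u\in\hW_J}u$. Let $w,w'\in\Gamma$, and suppose that $C_w$ occurs in $C_{w_J}C_{w'}$. We claim that on the fundamental alcove
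\begin{equation}\label{pos}
\sum_{u\in\hW_J}A_w(u\xi)\geqslant A_{w'}(\xi)\geqslant0 .
\end{equation}
It suffices to check this at rational interior points $\xi$. Such a point comes from a regular dominant integral weight of some level. The sum $\sum_u\Sigma_w(\tau,u\xi)$ is the series attached to the functional $v\mapsto c_w(C_{w_J}v)$. This functional is a nonnegative integral combination of the $c_v$, $v\in\hW^f$, in which $c_{w'}$ occurs. By \eqref{qchar}, all $\Sigma_v(\tau,\xi)$ are positive. This proves \eqref{pos}.

\emph{Step 3: $A_w$ is not identically zero.} Suppose that $A_w=0$ for some $w\in\Gamma$. Applying \eqref{pos} with $|J|=1$ repeatedly, we get $A_w=0$ for all $w$ in the left cell $\Gamma$. Then $H_{w,\theta_0}=0$, so $b\,\widehat c_w$ vanishes near $\theta_0$.

Choose $\phi\in\C[Q]^{W_0}$ which equals $1$ at the identity and $0$ on the rest of $Z_e$. By \eqref{phib}, on the compact torus the distribution $\phi\,b\,\widehat c_w$ is supported at $1$. Hence it is zero for all $w\in\Gamma$. Let $b'$ be the image of $\phi b$ under $e^\eta\mapsto e^{-\eta}$. The class $b'$ is supported over $\overline\OO$ and is killed by all $c_w$ with $w\in\Gamma$. By (C4), $b'$, and hence $\phi b$, lies in $\mathcal I_\OO\otimes\C$.

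On the other hand, $P/B$ lies in the Springer fiber of $e$. So the ring homomorphism $\C[Q]\to K(P/B)\otimes\C$ kills $\mathcal I_\OO$. It sends $\phi$ to $1$, and it sends $b$ to $\pm|W_0|$ times the class of a point. This is a contradiction.

\emph{Step 4: the minimum principle.} Let $\hW_J$ be the stabilizer of $\xi_0$, and put $A(\xi)=\sum_{u\in\hW_J}A_w(u\xi)$. Since $w$ is the longest element of $\hW_Jw$, we can take $w'=w$ in \eqref{pos}. Thus $A\geqslant A_w\geqslant0$ on the alcove. By $\hW_J$-invariance, $A\geqslant0$ in a neighborhood of $\xi_0$. By Step 3 and analyticity it is not identically zero there, and by \eqref{lap} it is superharmonic there. The strong minimum principle gives $|\hW_J|\,A_w(\xi_0)=A(\xi_0)>0$.
\end{proof}

\section{Nilpotent points of associated varieties}\label{s:nilp}

We recall the following results of Arakawa \cite[\S4]{A}. The functor $H_f$ is exact on ordinary modules. For a finitely generated ordinary $M$, the associated variety of $H_f(M)$ is $X(M)\cap S_f$, and $H_f(M)\ne0$ if and only if $f\in X(M)$.

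Complete $f$ to an $\mathfrak{sl}_2$-triple with neutral element $2\zeta\in\h$. Let $\Pi_0$ be the product of the positive roots vanishing on $\zeta$. The reduction of the Weyl module induced from a $\g$-module $E$ has character $\operatorname{tr}_E(q^{L_0-\zeta})\ch H_f(V)$, see \cite{KRW}. By exactness, $\ch H_f(M)$ is the sum of the characters of the reductions of the constituents of $M$. Weyl's formula shows that, up to a nonzero factor,
\begin{equation}\label{DS}
\ch H_f(L(w,\hl))=\sum_{v\in\hW}c_w(v)\,\Pi_0(\nu_v-\kappa\zeta)\,q^{|\nu_v-\kappa\zeta|^2/2\kappa},
\end{equation}
where $\nu_v$ is the finite part of $v^{-1}\hl$.

\begin{Prop}\label{nilp}
\begin{enumerate}
\item[(a)] If $M$ is finitely generated and ordinary and $f\in X(M)\cap\N$, then $f\in\overline{\bd(\OO(L))}$ for some constituent $L$ of $M$.
\item[(b)] If $L$ is irreducible and ordinary and $\OO(L)$ is special, then $\bd(\OO(L))\subset X(L)$.
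\end{enumerate}
\end{Prop}
\begin{proof}
(a) Choose a constituent $L=L(w,\hl)$ with $H_f(L)\ne0$. Let $W_\zeta\subset\hW$ be the stabilizer of $\zeta$. It is conjugate to a finite standard parabolic subgroup $\hW_J$. It is also the Weyl group of the centralizer $\g'$ of $\exp(2\pi i\zeta)$. The element $f$ is even in $\g'$, so its Springer representation in $\g'$ is the special representation $E$ of $W_\zeta$ generated by $\Pi_0$.

Group the terms of \eqref{DS} by the cosets $vW_\zeta$. The exponent of $q$ is constant on a coset. The coefficient is $c_w(va)$, where
\[
a=\sum_{u\in W_\zeta}\Pi_0(\nu_{vu}-\kappa\zeta)\,u
\]
lies in the $E$-isotypic ideal of $\C W_\zeta$. Conjugate $a$ into $\C\hW_J$. It becomes a combination of elements $C_u$ with $u\leqslant_{LR}\mathbf c$, where $\mathbf c$ is the two-sided cell of $\hW_J$ whose family contains $E\otimes\varepsilon$. The special representation of $\mathbf c$ is the Springer representation of the dual of $f$ in $\g'$. By (C3), the orbit attached to $\mathbf c$ is Sommers' dual of the pair consisting of $f$ and the class of $\exp(2\pi i\zeta)$ \cite{So}. This orbit is $\leqslant\bd(G\cdot f)$ by \cite[Proposition 2.3]{Ac}.

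Therefore $va$ is a combination of elements $C_u$ with $\OO(u)\leqslant\bd(G\cdot f)$. Since \eqref{DS} is nonzero, $\OO(w)\leqslant\bd(G\cdot f)$. Hence $G\cdot f\leqslant\bd^2(G\cdot f)\leqslant\bd(\OO(w))$.

(b) Let $L=L(w,\hl)$ and $I=\Ann L$. By (C2) and (C3), there is $w'\sim_Rw$ whose left cell meets $W$. Write $w'=vu$ with $v\in\hW^f$ and $u\in W$. By \cite{G}, $u$ lies in the left cell of $w'$, so $\OO(u)=\OO(L)$. By Lemma~\ref{right}, $I$ kills $L(w',\hl)$.

The lowest energy component of $L(w',\hl)$ is the irreducible $\g$-module with highest weight $u^{-1}\nu_v-\rho$. The weight $\nu_v$ is dominant. The element $u$ is the longest one in $\operatorname{Stab}_W(\nu_v)u$, because $w'$ is the longest one in $\operatorname{Stab}(\hl)w'$. By \cite{BV1}, the annihilator of this $\g$-module in $U(\g)$ has associated variety $\overline{\bd(\OO(L))}$.

For a homogeneous $a\in I$, the zero mode of $a$ gives an element of this annihilator. Its symbol is the image of $a$ in $\C[\g]=V/t^{-2}\g[t^{-1}]V$, whenever this image is nonzero. Hence every $f\in\bd(\OO(L))$ lies in $X(V/I)$, that is, $H_f(V/I)\ne0$. Since $\zeta$ is conjugate to $-\zeta$, the module $H_f((V/I)^\vee)$ has the same character. So $f\in X((V/I)^\vee)\subset X(L)$ by Lemma~\ref{iota}(b).
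\end{proof}

\section{Wakimoto modules}\label{s:wak}

\subsection{Induced ideals}
Let $\fl\oplus\fu$ be a standard parabolic subalgebra and $\fu^-$ the opposite nilradical. Write $\fl=\fl'\oplus\fz$ with $\fl'=[\fl,\fl]$. Let $V(\fl)$ be the tensor product of $V(\fl')$, for the same $\kappa$, and the Heisenberg vertex algebra of $\fz$ at level $\kappa$. Denote its currents by $J_y$, $y\in\fl$. Let $\cD$ be the $\beta\gamma$-system of $\fu$, with fields
\[
\beta_\alpha(z)=\sum\beta_{\alpha,m}z^{-m-1},\qquad\gamma^\alpha(z)=\sum\gamma^\alpha_mz^{-m}
\]
indexed by the roots $\alpha$ of $\fu$. The parabolic Wakimoto homomorphism $\varphi\colon V\to V(\fl)\otimes\cD$ of \cite{dBF}, \cite[\S6.3]{Fr} has the form
\begin{equation}\label{wak}
\varphi(y)=\sum{:}a_y^\alpha(\gamma)\beta_\alpha{:}+\sum b_y^i(\gamma)J_{y_i}+\sum d^\alpha_y(\gamma)\partial\gamma^\alpha .
\end{equation}
Here $y_i$ is a basis of $\fl$, and $a$, $b$, $d$ are polynomials. We regard $\gamma$ as a point of $\fu$. The formulas have the following properties.
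\begin{itemize}
\item For $y\in\fu$ only the first sum occurs, and it equals $\beta_y$ at $\gamma=0$.
\item For $y\in\fl$, $\varphi(y)$ is $J_y$ plus terms ${:}\gamma\beta{:}$.
\item For $y\in\fu^-$ we have $a_y(0)=b_y(0)=0$. The part of the second sum which is linear in $\gamma$ is $\pm J_{[\gamma,y]_\fl}$, where $[\gamma,y]_\fl$ is the $\fl$-component.
\end{itemize}

For an ideal $I'\subset V(\fl')$ let $\Ind I'$ be the preimage under $\varphi$ of the ideal generated by $I'$. The modes of the free fields act irreducibly on their vacuum module, so every ideal of $V(\fl)\otimes\cD$ is generated by its intersection with $V(\fl')$. Hence for a $V(\fl)$-module $Z$ and any nonzero $\cD$-module $\cM$,
\begin{equation}\label{annind}
\Ann_V(Z\otimes\cM)=\Ind\big(\Ann_{V(\fl')}Z\big).
\end{equation}

Let $N$ be an ordinary $V(\fl')$-module and $\mu\in\fz^*$. Let $\Wak(N,\mu)$ be the tensor product of $N$, the Fock module of weight $\mu$, and $\cD$. This is an exact functor of $N$ with values in $\mathcal O$. At the level of characters it takes Verma modules to Verma modules. So if $N$ is irreducible, with label $w$ in the affine Weyl group $\hW_\fl=Q_\fl\rtimes W_\fl\subset\hW$ of $\fl'$, then
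\begin{equation}\label{wakchar}
\widehat R\ch\Wak(N,\mu)=\sum_{v\in\hW_\fl}c^\fl_w(v)e^{v^{-1}\widehat\nu}
\end{equation}
for some weight $\widehat\nu$. Here $c^\fl_w$ is the functional $c_w$ for $\hW_\fl$.

\begin{Lem}\label{generic}
Let $N$ be irreducible and ordinary.
\begin{enumerate}
\item[(a)] If the highest weight of $\Wak(N,\mu)$ is nonintegral on every root of $\fu$, then $\Wak(N,\mu)$ is irreducible.
\item[(b)] If $I\subset\Ind(\Ann N)$, then $\gw(V/I)\geqslant\gw(N)+\dim\g-\dim\fl'$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The integral Weyl group is $\hW_\fl$. So \eqref{wakchar} agrees with formula \eqref{char} for the irreducible module with the same highest weight.

(b) Choose $\mu$ as in (a). By \eqref{annind} and Lemma~\ref{pbw}, after dividing by the highest weight term we have
\[
\ch\Wak(N,\mu)\leqslant\prod_{\alpha>0}(1-e^{-\alpha})^{-1}\ch(V/I).
\]
Substitute $q=e^{-2\pi t}$ and $e^\alpha=e^{2\pi t\alpha(\zeta)}$, where $0<\alpha(\zeta)\leqslant\epsilon$ for all positive roots. The product grows polynomially in $1/t$. Discard the modes $\gamma_0$ on the left. What remains is $N$ together with $\dim\g-\dim\fl'$ free bosons. On both sides the substitution changes the energy by a factor between $1-\epsilon$ and $1+\epsilon$, up to an additive constant. Hence
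\[
\frac{\gw(N)+\dim\g-\dim\fl'}{1+\epsilon}\leqslant\frac{\gw(V/I)}{1-\epsilon}.
\]
Let $\epsilon\to0$.
\end{proof}

\begin{Lem}\label{const}
Let $N$ be irreducible and ordinary, and suppose that $\Wak(N,\mu)$ has integral weights. Then every constituent $L$ of $\Wak(N,\mu)$ satisfies $\OO(L)\geqslant\Sat\OO(N)$.
\end{Lem}
\begin{proof}
Put $\OO=\Sat\OO(N)$. Let $\mathbf I\subset\Z\hW$ be the two-sided ideal spanned by the $C_v$ with $\OO(v)\not\geqslant\OO$. Let $c$ be the extension of $c^\fl_w$ to $\hW$ by zero. By \eqref{char} and \eqref{wakchar}, it suffices to show that $c(\mathbf I)=0$. Indeed, then every left translate of $c$ is a combination of the $c_v$ with $\OO(v)\geqslant\OO$.

An equivariant complex on $\fn$ which is acyclic on $\fn\cap U_\OO$ pulls back to a complex on $\fn\cap\fl$ which is acyclic on $\fn\cap U_{\OO(N)}$. Decompose the latter according to the characters of the center of the Levi subgroup, and apply (C4) for $\fl'$. We find that the functional $e^\eta\mapsto c(t_\eta)$ vanishes on $\mathcal I_\OO$.

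Put $c'(v)=\sum_{u\in W}\varepsilon(u)c(vu)$. This functional factors through the anti-spherical module, and $c'(t_\eta)=|W_\fl|\,c(t_\eta)$. By (C4), $c'(\mathbf I)=0$.

Choose $\eta\in Q\cap\fz$ with stabilizer $W_\fl$. For $v=t_\xi u$ with $u\in W$ we have
\[
t_{m\eta}vt_{-m\eta}=t_{\xi+m(\eta-u\eta)}u .
\]
If $u\in W_\fl$, this element equals $v$. If $u\notin W_\fl$, then $(\eta-u\eta,\eta)>0$, so for large $m$ its translation part is not in $Q_\fl$. In both cases $c'(t_{m\eta}vt_{-m\eta})=|W_\fl|\,c(v)$ for $m\gg0$. Since $\mathbf I$ is a two-sided ideal, $c(\mathbf I)=0$.
\end{proof}

\subsection{Irregular Wakimoto modules}
Let $\cM$ be the $\cD$-module freely generated by a vector $v_0$ with $\beta_mv_0=0$ for $m\geqslant1$ and $\gamma_mv_0=0$ for $m\geqslant0$. For $x\in\fl$ let $M_x$ and $M_x^\fl$ be the modules over $V$ and $V(\fl)$ freely generated by an $x$-Whittaker vector.

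\begin{Prop}\label{irreg}
Let $x\in\fl$, and assume that $\ad x$ is invertible on $\fu$. Then $M_x\simeq M_x^\fl\otimes\cM$. Every quotient of $M_x$ has the form $Z\otimes\cM$, where $Z$ is a quotient of $M_x^\fl$.
\end{Prop}
\begin{proof}
\emph{Step 1: a filtration.} Give the modes $y_m$, $J_m$, $\beta_m$ the weight $1-m$, and give $\gamma_m$ the weight $-m$. The modes of $J$, $\beta$, $\gamma$ of positive weight are called creation operators. The other ones, with $J_{y,1}$ replaced by $J_{y,1}-(x,y)$, are called annihilation operators.

The weight of a commutator is smaller than the sum of the weights. So for every quotient $Z$ of $M_x^\fl$, the module $Z\otimes\cM$ has an increasing filtration by weight which starts in degree $0$, and
\[
\gr(Z\otimes\cM)=\gr Z\otimes\C[\beta_{m\leqslant0},\gamma_{m<0}].
\]
A creation operator of weight $j$ has filtration degree $j$. An annihilation operator of weight $j$ has filtration degree $\leqslant j-1$.

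Write $\varphi(y)_m$ as a locally finite sum of monomials with the annihilation operators on the right. The monomials coming from the first two sums in \eqref{wak} have weight $1-m$. The remaining ones come from the third sum and from reordering $\beta_0$ and $\gamma_0$. They involve only $\gamma$ and have weight $-m$. For $y\in\fu$ they do not occur, as one sees from the action of $\fz$.

For $m\geqslant1$, every monomial other than the constant $\delta_{m,1}(x,y)$ contains an annihilation operator. So $\varphi(y)_m-\delta_{m,1}(x,y)$ lowers the filtration. Consequently the generator of $M_x^\fl\otimes\cM$ is an $x$-Whittaker vector, and every nonzero $\hg$-submodule of $Z\otimes\cM$ contains an $x$-Whittaker vector.

\emph{Step 2: the isomorphism.} For $m\leqslant0$, the operator $\varphi(y)_m$ acts on the polynomial ring $\gr(M_x^\fl\otimes\cM)$ as multiplication by a polynomial of weight $1-m$. The linear part of this polynomial is $\beta_{y,m}$, $J_{y,m}$ or $\pm(x,[\gamma_{m-1},y])$, for $y$ in $\fu$, $\fl$ or $\fu^-$ respectively. By our assumption on $x$, these linear parts form a basis of the space of variables. All variables have positive weight, so $\gr M_x\to\gr(M_x^\fl\otimes\cM)$ is an isomorphism.

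\emph{Step 3: Whittaker vectors.} We claim that every $x$-Whittaker vector $v\in Z\otimes\cM$ lies in $Z\otimes v_0$. Let $\pr$ be the projection which sets all the variables $\gamma_m$ to zero. Let $z\otimes v_0$ be the component of $v$ of degree zero in the variables $\beta,\gamma$, and put $v'=v-z\otimes v_0$.

For $m\geqslant1$, the vector $z\otimes v_0$ is killed by $\varphi(y)_m$ if $y\in\fu$. It is killed by $\pr\circ\varphi(y)_m$ if $y\in\fu^-$, because every monomial then contains a mode of $\gamma$. Hence the same operators kill $v'$. Suppose that $v'\ne0$, and let $\bar v$ be its symbol. The operator $\varphi(y)_m$ has filtration degree $\leqslant-m$ for $y\in\fu\oplus\fu^-$. Its symbol in degree $-m$ is given by the monomials of weight $1-m$ with exactly one annihilation operator.

For $y\in\fu$ this symbol is $\pm\partial/\partial\gamma^y_{-m}$ plus terms which do not lower the degree in $\gamma$. So the component of $\bar v$ of lowest degree in $\gamma$ does not depend on $\gamma$. In other words, $\pr\bar v\ne0$. By the construction of $v'$, the element $\pr\bar v$ depends on some variable $\beta_{-j}$, $j\geqslant0$. Choose the largest such $j$, and put $m=j+1$.

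For $y\in\fu^-$, a monomial in the symbol of $\varphi(y)_m$ survives $\pr$ only if it contains no creation operator $\gamma$. Such a monomial is an annihilation operator $\gamma_i$ times either a creation operator, in which case $i\geqslant m$, or a constant, in which case $i=m-1$. The terms with $i\geqslant m$ kill $\pr\bar v$, by the choice of $j$. We obtain $(x,[\gamma_j,y])\pr\bar v=0$ for all $y\in\fu^-$. Since $\ad x$ is invertible on $\fu$, this says that $\pr\bar v$ does not depend on the variables $\beta_{-j}$. This contradiction proves that $v=z\otimes v_0$.

For $y\in\fl$ and $m\geqslant1$, the operator $\varphi(y)_m$ acts on $Z\otimes v_0$ as $J_{y,m}$. So $z$ is an $x$-Whittaker vector of $Z$.

\emph{Step 4: submodules.} Let $M\subset M_x^\fl\otimes\cM$ be a $\hg$-submodule. Let $Z'\subset M_x^\fl$ be the largest submodule with $Z'\otimes\cM\subset M$. Suppose that the image of $M$ in $(M_x^\fl/Z')\otimes\cM$ is nonzero. By Steps 1 and 3, it contains a Whittaker vector $z\otimes v_0$. By Step 2, this vector generates $Z''\otimes\cM$, where $Z''$ is the submodule generated by $z$. This contradicts the choice of $Z'$. Hence $M=Z'\otimes\cM$.
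\end{proof}

\section{Proof of the main result}\label{s:proof}

We prove Propositions~\ref{induced}, \ref{orbitD} and Theorem~\ref{main} together, by induction on the rank of $\g$. Rank zero is trivial. Throughout this section $L$ is an irreducible ordinary module, $\OO=\OO(L)$, $I=\Ann L$, and $D\subset V/I$ is the submodule from Proposition~\ref{duflo}.

\subsection{Infinite cells are induced}

\begin{Prop}\label{induced}
\begin{enumerate}
\item[(a)] If $\OO$ is not distinguished, there are a proper standard Levi subalgebra $\fl$ and an irreducible ordinary $V(\fl')$-module $N$ such that $I=\Ind(\Ann N)$ and $\OO=\Sat\OO(N)$.
\item[(b)] In all cases $\gw(L)=\dim\g-3|\OO|^2/\kappa$.
\end{enumerate}
\end{Prop}
\begin{proof}
By Proposition~\ref{lower} we may assume that $\OO$ is not distinguished. By (C2) and Lemma~\ref{right}, there are infinitely many irreducible ordinary modules with orbit $\OO$ and annihilator $I$. The finite parts of their highest weights form an infinite set $\Omega$ of dominant integral weights. Let $T$ be an irreducible component of the Zariski closure of $\Omega$ with $\dim T>0$.

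If a positive root is constant on $T$, then each simple root in its support is bounded on $\Omega\cap T$, and hence is constant on $T$. So the roots that are constant on $T$ are the roots of a proper standard Levi subalgebra $\fl$. All points of $T$ have the same restriction to $\h\cap\fl'$. It is the highest weight of an irreducible ordinary $V(\fl')$-module $N$. For $\nu\in T$ let $\Wak_\nu$ be the module $\Wak(N,\mu)$ with highest weight $\nu$.

The condition that $I$ kills $L(\nu)$ is Zariski closed in $\nu$, since it is expressed by the action of the zero modes of $I$ on the highest weight vector. So it holds on $T$. A very general $\nu\in T$ is nonintegral on every root of $\fu$, and then $L(\nu)=\Wak_\nu$ by Lemma~\ref{generic}(a). By \eqref{annind}, $I\subset\Ind(\Ann N)$.

Now take $\nu\in\Omega\cap T$. The module $L(\nu)$ is a constituent of $\Wak_\nu$. This gives $\Ind(\Ann N)\subset I$, and also $\OO\geqslant\Sat\OO(N)$ by Lemma~\ref{const}. Combining Proposition~\ref{upper}, Lemma~\ref{iota}(a), Lemma~\ref{generic}(b) and part (b) for $\fl'$, we obtain
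\[
\dim\g-\frac{3|\OO|^2}{\kappa}\geqslant\gw(L)=\gw(V/I)\geqslant\dim\g-\frac{3|\OO(N)|^2}{\kappa}.
\]
By Lemma~\ref{kempf}, $\OO=\Sat\OO(N)$ and both inequalities are equalities.
\end{proof}

\begin{Prop}\label{orbitD}
We have $\OO(D)=\OO$. Every constituent of $V/I$ has orbit $\geqslant\OO$.
\end{Prop}
\begin{proof}
By Propositions~\ref{duflo} and~\ref{induced}(b), $|\OO(D)|=|\OO|$. In view of Lemma~\ref{kempf}, the first claim follows once we know that the two orbits are comparable.

Suppose that $\OO$ is distinguished. By Proposition~\ref{nilp}(b), $\bd(\OO)\subset X(L)=X(D)$. By Proposition~\ref{nilp}(a), $\bd(\OO)\leqslant\bd(\OO(D))$. Hence
\[
\OO(D)\leqslant\bd^2(\OO(D))\leqslant\bd^2(\OO)=\OO .
\]

Otherwise take $\fl$ and $N$ as in Proposition~\ref{induced}(a). The map $\varphi$ embeds $V/I$ in $\Wak(V(\fl')/\Ann N,0)$. So $D$ is a constituent of $\Wak(N',0)$ for some constituent $N'$ of $V(\fl')/\Ann N$. By induction $\OO(N')\geqslant\OO(N)$, and Lemma~\ref{const} gives $\OO(D)\geqslant\OO$.

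For the second claim, let $L_1$ be a constituent of $V/I$ whose orbit is minimal. The submodule provided by Lemma~\ref{sub} contains $D$, so $\OO\geqslant\OO(L_1)$. By Lemma~\ref{pbw}, $\gw(L_1)\leqslant\gw(V/I)=\gw(L)$, so $|\OO(L_1)|\geqslant|\OO|$. Therefore $\OO(L_1)=\OO$.
\end{proof}

\subsection{The two inclusions}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that $\cS(\OO)\subset X(L)$. For distinguished $\OO$ this is Proposition~\ref{nilp}(b). Otherwise take $\fl$ and $N$ as in Proposition~\ref{induced}(a). Let $x\in\fz+X(N)$ be such that $\ad x$ is invertible on $\fu$. Tensor the module given by Lemma~\ref{dual} for $N$ with a Whittaker module over the Heisenberg algebra. We obtain a quotient $Z$ of $M_x^\fl$ with $\Ann_{V(\fl')}Z=\Ann N$.

By Proposition~\ref{irreg}, $Z\otimes\cM$ is generated by an $x$-Whittaker vector. By \eqref{annind}, its annihilator is $I$, so $D$ acts on it nontrivially. Lemma~\ref{lead} and Proposition~\ref{duflo} give $x\in X(D)=X(L)$. The points $x$ that we considered are dense in $\fz+X(N)$, and $X(N)=\cS(\OO(N))$ by induction. The inclusion follows from \eqref{trans}.

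Conversely, let $x\in X(L)$ have Jordan decomposition $x=x_s+x_n$. If $x_s=0$, then $x\in\overline{\bd(\OO)}\subset\cS(\OO)$ by Proposition~\ref{nilp}(a). Assume that $x_s\ne0$. After conjugation, the centralizer of $x_s$ is a proper standard Levi subalgebra $\fl$. Then $x_s\in\fz$, $x_n\in\fl'$, and $\ad x$ is invertible on $\fu$.

By Lemma~\ref{dual} and Proposition~\ref{irreg}, there is a quotient $Z$ of $M_x^\fl$ with $\Ann(Z\otimes\cM)=I$. Put $I'=\Ann_{V(\fl')}Z$, so that $I=\Ind I'$. Then $V/I$ embeds in $\Wak(V(\fl')/I',0)$. Hence $D$ is a constituent of $\Wak(N',0)$ for some constituent $N'$ of $V(\fl')/I'$. Choose a constituent $N$ of $V(\fl')/I'$ whose orbit is minimal and satisfies $\OO(N)\leqslant\OO(N')$. Proposition~\ref{orbitD} and Lemma~\ref{const} give
\[
\OO=\OO(D)\geqslant\Sat\OO(N).
\]
On the other hand $I\subset\Ind(\Ann N)$. By Lemma~\ref{generic}(b), Lemma~\ref{iota}(a) and Proposition~\ref{induced}(b), we have $|\OO(N)|\geqslant|\OO|$. Thus $\OO=\Sat\OO(N)$.

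By Lemma~\ref{sub}, there is a nonzero finitely generated submodule $K\subset V(\fl')/I'$ whose constituents have orbits $\geqslant\OO(N)$. It acts nontrivially on $Z$, by the definition of $I'$. Its fields commute with the Heisenberg algebra, so it acts nontrivially on the $V(\fl')$-submodule generated by the Whittaker vector of $Z$. Lemma~\ref{lead} gives $x_n\in X(K)$. Since $\bd$ reverses the order, Proposition~\ref{nilp}(a) gives
\[
x_n\in\overline{\bd(\OO(N))}\subset\cS(\OO(N)).
\]
By \eqref{trans}, $x\in\cS(\OO)$.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The closure of a Jordan class is irreducible and determines the class. So $\cS(\OO)$ determines the pair $(\fl,\bd(\OO_\fl))$ up to conjugacy. It also determines $\OO_\fl=\bd^2(\OO_\fl)$. This proves (a).

The variety $\cS(\OO)$ is nilpotent exactly when $\fl=\g$, so (b) follows from (C2).

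By Theorem~\ref{main} and Proposition~\ref{nilp}(a), $X(L)\cap\N=\overline{\bd(\OO(L))}$. Now (c) follows from the results of \cite{A} recalled in Section~\ref{s:nilp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Write $L_k(\g)=L(w,\hl)$, and let $w_J$ be the longest element of the stabilizer of $\hl$. By \cite[Theorem 4.2.1]{SYZ1}, $\OO(w_J)=\OO_\kappa$. Since $w\leqslant_Rw_J$, we have $\OO(w)\leqslant\OO_\kappa$.

By (C2), there is $w'\in\hW^f$ with $w'\sim_Rw_J$. The annihilator of $L'=L(w',\hl)$ is a proper ideal, so it kills $L_k(\g)$. Hence $\gw(L_k(\g))\leqslant\gw(L')$ by Lemmas~\ref{pbw} and~\ref{iota}(a). By Proposition~\ref{induced}(b) and Lemma~\ref{kempf}, $\OO(w)=\OO_\kappa$. It remains to apply Theorem~\ref{main}.
\end{proof}

\section{Possible generalizations}\label{s:gen}

\subsection{Other levels and other types}
We have treated only simply laced $\g$ and integer levels. The proofs of Proposition~\ref{duflo} and Proposition~\ref{irreg} use neither assumption. In general one has to replace $\hW$ by the integral Weyl group. We expect that Theorem~\ref{main} then holds with $\bd$ replaced by the covering duality used in \cite{SYZ2}. The main point to be supplied is the analogue of Proposition~\ref{nilp}, and we do not prove it here.

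\subsection{Multiplicities}
Theorem~\ref{main} describes $X(L)$ only as a set. It would be interesting to compute the generic rank of $L/(t^{-2}\g[t^{-1}])L$ on $X(L)$. This number should play the role of the Goldie rank, and it is natural to look for a formula in terms of the canonical basis studied in \cite{BKK}.

\end{document}
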